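# The Willmore conjecture for hypersurfaces in dimension three and in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n=3$ and for all sufficiently large $n$, we prove that the Willmore torus $S^1\times S^{n-1}$ minimizes the conformal Willmore energy among all closed immersed hypersurfaces of $S^{n+1}$ that are not topological spheres. It is the only minimizer up to Möbius transformations. We also prove the Guo–Li–Wang conjecture for $S^m\times S^m$ and $S^m\times S^{m+1}$ in every dimension, and obtain more than 93% of the conjectured bound in all other cases.

## 1. Introduction

Let $M^n$ be closed and connected, with $n\ge3$. Write $S=S^{n+1}$ and $\omega_j=|S^j|$. The Willmore energy of an immersion $f:M\to S$ is the Möbius invariant
$$\mathcal E(f)=\int_M|A^\circ|^n\,dV,$$
where $A^\circ$ is the trace-free second fundamental form. Up to a factor depending on $n$, this is the functional $\mathcal W$ of Ni–Wang–Xie [NWX].

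For $1\le k\le n-1$ and $l=n-k$, the Willmore torus and its energy are
$$T_k=S^k\big(\sqrt{l/n}\big)\times S^l\big(\sqrt{k/n}\big),\qquad \mathcal E_k=k^{l/2}l^{k/2}\omega_k\omega_l .$$
Guo, Li and Wang [GLW] conjectured in 2001 that every embedded $S^k\times S^l$ has $\mathcal E\ge\mathcal E_k$. Ni, Wang and Xie recall this conjecture and note that it is unknown which non-spherical topological type has the least energy.

**Previous results.** For $n=2$ the conjecture is the theorem of Marques and Neves [MN], recently extended to tori in every codimension by Ni and Wang [NW]. For $n\ge3$, the tori $T_k$ are stable [GLW], and [NWX] gives the sharp bound for flat $n$-tori. The best general bound I know is Pinkall's [P]. For $S^k\times S^l$ it gives less than $\mathcal E_k/\sqrt2$. To my knowledge, no case of the conjecture with $n\ge3$ was known.

**Theorem A.** *There is $n_0$ such that the following holds for $n=3$ and for all $n\ge n_0$. If $M$ is not homeomorphic to $S^n$, then every immersion $f:M\to S^{n+1}$ satisfies*
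$$\mathcal E(f)\ge\mathcal E_1=2\pi\sqrt{n-1}\;\omega_{n-1}.$$
*Equality holds exactly when $f$ is an embedding onto a Möbius image of $T_1$.*

Let $V_k=(k/n)^{k/2}(l/n)^{l/2}\omega_k\omega_l$ be the volume of the minimal Clifford product, and let $V_*=\min_kV_k$.

**Theorem B.** *Let $M\subset S^{n+1}$ be embedded, with $H_k(M;\mathbb F)\ne0$ for some field $\mathbb F$ and some $1\le k\le n-1$. Then*
$$\mathcal E(M)\ge (V_*/V_k)\,\mathcal E_k>0.93\,\mathcal E_k .$$
*If $|n-2k|\le1$, then $\mathcal E(M)\ge\mathcal E_k$, with equality exactly for the Möbius images of $T_k$.*

I have not computed $n_0$, and I do not prove the sharp bound for the remaining pairs $(n,k)$.

Theorem B and the case $n=3$ of Theorem A use the following result from a recent preprint. The case $n\ge n_0$ is independent of it and uses no minimal surface theory.

**Solomon–Yau theorem** [O]. *For $n\ge2$, a closed connected minimal hypersurface of $S^{n+1}$ that is not totally geodesic has volume at least $V_*$.*

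**Method.** Marques and Neves use the distance to a hypersurface. We use instead the least radius $c(p)$ of a ball about $p$ that carries a given homology class. Such minimax values are familiar in symplectic topology [V]. The level sets of $c$ have area controlled by $\mathcal E$, and Möbius transformations turn them into a canonical family of degree one. Min-max then gives Theorem B. For large $n$ and $k=1$, we replace min-max by a balancing argument in the style of Hersch [H] and the spectral gap of the sphere.

## 2. Preliminaries

Put $d_j=\omega_j(j/2\pi e)^{j/2}$, so that $V_k/\omega_n=d_kd_l/d_n$. Binet's formula gives
$$\log\frac{d_j}{\sqrt2}=\int_0^\infty e^{-jt/2}\,d\pi(t),\qquad d\pi=\Big(\frac1t-\frac1{2\sinh (t/2)}\Big)\frac{dt}t>0 .$$
Hence
$$\log\frac{V_k}{\sqrt2\,\omega_n}=\int_0^\infty\big[1-(1-e^{-kt/2})(1-e^{-lt/2})\big]\,d\pi(t).$$
So $V_k/\omega_n$ decreases in both $k$ and $l$. It lies in $(\sqrt2,\pi/2]$ and equals $3/2$ for $k=l=2$. Since $d_j$ is decreasing and log-convex,
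$$V_*=V_{\lfloor n/2\rfloor},\qquad V_*/V_k>\sqrt2/d_1=\sqrt{e/\pi}>0.93 .$$

Let $\kappa_1\ge\dots\ge\kappa_n$ be the eigenvalues of $A=-d\nu$, where $\nu$ is a unit normal. For $1\le j\le n-1$ define
$$P_j(\kappa)=|\det(\kappa-A)|\,\mathbf 1_{[\kappa_{j+1},\kappa_j]}(\kappa),\qquad e_j=\max P_j .$$
These are continuous in $(A,\kappa)$. Reversing $\nu$ replaces $P_j(\kappa)$ by $P_{n-j}(-\kappa)$.

Set $\gamma_k=n^{-n/2}(l/k)^{(l-k)/2}$. Then
$$\gamma_k\mathcal E_k=V_k,\qquad \gamma_k=\gamma_{n-k},\qquad \frac{\gamma_j}{\gamma_1}\le\frac{2^{2-n/2}}{n-1}\quad(2\le j\le n-2).\tag{1}$$
The first part of the next lemma is the pointwise inequality behind [P].

**Lemma 1.** *Let $\lambda$ and $\mu$ be the means of the first $k$ and the last $l$ principal curvatures. Then*
$$e_k\le k^kl^ln^{-n}(\lambda-\mu)^n\le\gamma_k|A^\circ|^n .$$
*If $P_k(0)=\gamma_k|A^\circ|^n\neq0$, the principal curvatures are $\lambda>0$ ($k$ times) and $\mu=-l\lambda/k$ ($l$ times). If $n=3$, then $e_1+e_2=\gamma_1|A^\circ|^3$.*

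*Proof.* On $[\kappa_{k+1},\kappa_k]$, AM–GM gives
$$P_k(\kappa)\le(\lambda-\kappa)^k(\kappa-\mu)^l\le k^kl^ln^{-n}(\lambda-\mu)^n .$$
Also $|A^\circ|^2\ge\frac{kl}n(\lambda-\mu)^2$. The equality cases of these inequalities give the second claim.

For $n=3$, the sum $e_1+e_2$ is the difference of the critical values of $z^3-\frac12|A^\circ|^2z-\det A^\circ$. This difference is $4\cdot6^{-3/2}|A^\circ|^3=\gamma_1|A^\circ|^3$. ∎

**Lemma 2.** *Suppose $\mathcal E(f)\le\mathcal E_1$ and $M$ is not homeomorphic to $S^n$. If $n=3$, then $H_1(M;\mathbb F)\ne0$ for some field $\mathbb F$. If $n\ge5$, then $H_1(M;\mathbb Z_2)=\mathbb Z_2$.*

*Proof.* Project stereographically to $\mathbb R^{n+1}$. Let $m_j(\xi)$ count the critical points of index $j$ of the height function in the direction $\xi\in S^n$. The area formula for the Gauss map and Lemma 1 give
$$\int_{S^n}\sum_{j=1}^{n-1}\frac{\gamma_1}{\gamma_j}\,m_j\le2\gamma_1\mathcal E(f)\le 2V_1<4\omega_n .$$
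So some Morse function has $\sum_{j=1}^{n-1}(\gamma_1/\gamma_j)m_j<4$.

If $n=3$, then $m_1+m_2\le3$, so $M$ has Heegaard genus at most one. As $M\not\cong S^3$, the group $\pi_1(M)$ is cyclic and nontrivial.

If $n\ge5$, then (1) gives $m_2=\dots=m_{n-2}=0$ and $m_1+m_{n-1}\le3$. So $\pi_1(M)$ is free, and its rank is at most one by mod 2 Poincaré duality. If the rank were zero, $M$ would be a homotopy sphere, hence homeomorphic to $S^n$ by Smale's theorem. ∎

## 3. The minimax radius

We work in one of two settings.

* **(I)** $X=M$ is immersed by $f$, and $\mathcal N$ is the double cover of $M$ consisting of both unit normals.
* **(II)** $M$ is embedded, $X$ is the closure of a component of $S\setminus M$, $f$ is the inclusion, and $\mathcal N\cong M$ consists of the outward unit normals.

Fix $0\ne\alpha\in H_k(X;\mathbb F)$ with $1\le k\le n-1$. For $p\in S$ define
$$c(p)=\inf_{\zeta}\ \max_{x\in\operatorname{supp}\zeta}d(p,f(x)),$$
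where $\zeta$ ranges over the singular cycles representing $\alpha$. This function is 1-Lipschitz in $p$, and also in $f$ for the uniform distance.

For $v\in\mathbb R^{n+2}$ with $|v|<1$, let
$$\varphi_v(x)=v+(1-|v|^2)\frac{x+v}{|x+v|^2}.$$
This is a Möbius transformation of $S$. Let $c_v$ be the function $c$ for $\varphi_v\circ f$. For $|v|=1$ set $c_v=d(\cdot,v)$.

For $|v|\le1$, the metric $g_v=|x+v|^{-4}g_S$ on $S\setminus\{-v\}$ has constant curvature $(1-|v|^2)^2$. The principal curvatures of $f$ in this metric are $|f+v|^2\kappa_i+2\langle v,\nu\rangle$. For $|v|<1$ we have $\varphi_v^*g_S=(1-|v|^2)^2g_v$, and for $0<t<\pi$ we put
$$\mathcal A(v,t)=\sin^nt\int_{\mathcal N}P_k\Big(\frac{(1-|v|^2)\cot t-2\langle v,\nu\rangle}{|f+v|^2}\Big)dV\ \le\ \sin^nt\int_{\mathcal N}e_k\,dV.\tag{2}$$

**Lemma 3.** *(a) $|\nabla c_v|=1$ almost everywhere. For $|v|<1$ and every Borel function $\chi\ge0$,*
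$$\int_S\chi(c_v)\le\int_0^\pi\chi(t)\,\mathcal A(v,t)\,dt .$$
*(b) The map $v\mapsto c_v$ is continuous from the closed unit ball to $C^0(S)\cap H^1(S)$.*

*Proof.* (a) By the transformation rules above, it suffices to treat $v=0$. For $z=(x,\nu)\in\mathcal N$ put
$$\Phi(z,t)=\cos t\,f(x)+\sin t\,\nu .$$
The Jacobian of $\Phi$ is $\sin^nt\,|\det(\cot t-A)|$. If $p=\Phi(z,t)$, then $x$ is a critical point of $-\langle p,f\rangle$ on $M$, with Hessian $\cos t-\sin t\,A$. It is nondegenerate of index $j$ exactly when $\kappa_{j+1}<\cot t<\kappa_j$.

By Sard's theorem, for $p$ in an open set of full measure, $p\notin\pm f(M)$ and $-\langle p,f\rangle$ is Morse on $M$. For such $p$, the sublevel sets in $X$ change by attaching a $j$-cell at each preimage $(z,t)$ of index $j$.

In setting (II), the boundary critical points with the opposite normal cause no change. The interior critical points $\pm p$ give only cells of dimension $0$ or $n+1$.

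The class $\alpha$ can first appear only when a $k$-cell is attached. So $c(p)=t$ for some preimage $(z,t)$ of index $k$, and the area formula gives the inequality. Near $p$, the function $c$ agrees at each point with one of finitely many smooth functions of unit gradient. Hence $|\nabla c|=1$ almost everywhere.

(b) Continuity in $C^0$ is clear for $|v|<1$. Let $v\to v_0\in S$ from inside the ball. Then $\varphi_v\to v_0$ uniformly on compact subsets of $S\setminus\{-v_0\}$, and $Y=f^{-1}(-v_0)$ is finite.

Since $k<\dim X$, some representative of $\alpha$ avoids $Y$. This gives $c_v\le d(\cdot,v_0)+o(1)$ uniformly. Since $k\ge1$, every representative leaves a fixed disjoint union of contractible neighbourhoods of the points of $Y$. This gives $c_v\ge d(\cdot,v_0)-o(1)$ uniformly.

All the $c_v$ have the same Dirichlet energy, so uniform convergence implies convergence in $H^1$. ∎

## 4. Theorem B and dimension three

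**Proposition 4.** $\sup_{v,t}\mathcal A(v,t)\ge V_*$.

The proof follows the strategy of [MN]. The zero-centroid and dimension-reduction steps also appear in [O].

*Proof.* **Step 1: the family.** Consider the Allen–Cahn energy
$$E_\varepsilon(u)=\frac38\int_S\Big(\varepsilon|\nabla u|^2+\frac{(1-u^2)^2}{\varepsilon}\Big).$$
As usual, modify the potential outside $[-2,2]$ to be convex with quadratic growth. Then $E_\varepsilon$ is a $C^2$ Palais–Smale functional on $H^1(S)$, and its critical points satisfy $|u|\le1$.

On the $(n+3)$-cell $Q=\overline B^{\,n+2}\times[-\infty,\infty]$ define
$$u_{v,\tau}=\tanh\big((c_v-\tau)/\varepsilon\big).$$
By Lemma 3 this family is continuous in $H^1$. Since $\frac34\int_{\mathbb R}\operatorname{sech}^4=1$, its energy is at most $\sup\mathcal A$ in the interior of $Q$ and at most $\omega_n$ on $\partial Q$. Let $L_\varepsilon$ be the min-max value over all continuous maps $Q\to H^1$ with these boundary values. Then $L_\varepsilon\le\max(\omega_n,\sup\mathcal A)$.

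**Step 2: $\liminf_{\varepsilon\to0} L_\varepsilon>\omega_n$.** Consider the moments $\big(\int_S u\,p,\int_S u\big)\in\mathbb R^{n+3}$. For $|v|=1$ and finite $\tau$, the first is a negative multiple of $v$. For $\tau=\pm\infty$, the second is $\mp\omega_{n+1}$. So on $\partial Q$ the moment map is linearly homotopic to $-(v,\tanh\tau)$ without meeting zero.

By degree theory, every competing family therefore contains a function with zero moments. Modica's compactness and lower semicontinuity theorem [Mo] then gives a set of half volume and zero centroid whose perimeter is at most $\liminf L_\varepsilon$. This set is not a hemisphere, so its perimeter exceeds $\omega_n$.

**Step 3: the limit.** For small $\varepsilon$ there is a critical point at level $L_\varepsilon$ with Morse index at most $n+3$ [Gh, Ch. 10]. We use two known facts about bounded critical points of bounded energy as $\varepsilon\to0$.

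* Along a subsequence, their energy measures converge to the weight of a stationary integral $n$-varifold [HT, Gu].
* If the indices are bounded and $n\le6$, its support is a smooth embedded minimal hypersurface [TW, Gu].

We obtain such a varifold with mass in $(\omega_n,\sup\mathcal A]$. Suppose this mass is less than $V_*$.

If $n=3$, the varifold is smooth. It is connected and has multiplicity one because $V_*<2\omega_n$. By the Solomon–Yau theorem it is an equator, which is a contradiction.

If $n\ge4$, put $\Theta=V_*/\omega_n\le3/2$. We claim that, for $0\le j\le n$, every nonzero stationary integral $(j+1)$-cone in $\mathbb R^{j+2}$ of density less than $\Theta$ is a hyperplane of multiplicity one.

For $j=0$ the cone has fewer than three rays, so it is a line. For $j\ge1$, a tangent cone at a nonzero point splits off a line and has density less than $\Theta$. By induction and Allard's theorem, the link is smooth. As $\Theta<2$, it is connected and has multiplicity one. For $j=1$ it is a great circle. For $j\ge2$ it is an equator by the Solomon–Yau theorem, since $V_*/\omega_n$ decreases with the dimension.

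The case $j=n$ gives the contradiction. ∎

**The inequalities.** In Theorem B, Mayer–Vietoris gives a side $X$ of $M$ with $H_k(X;\mathbb F)\ne0$, and we use setting (II). For Theorem A with $n=3$, we may assume $\mathcal E(f)\le\mathcal E_1$, and Lemma 2 lets us use setting (I) with $k=1$. In both cases Lemma 1 gives
$$V_*\le\sup\mathcal A\le\int_{\mathcal N}e_k\le\gamma_k\mathcal E(f).\tag{3}$$
Since $\gamma_k\mathcal E_k=V_k$, the stated inequalities follow.

**Equality.** Suppose $|n-2k|\le1$ and $\mathcal E(f)=\mathcal E_k$. Choose $(v_i,t_i)$ with $\mathcal A(v_i,t_i)\to V_*$ and $v_i\to v$, where $|v|\le1$. By (2) and (3), $t_i\to\pi/2$.

Work in the metric $g_v$, whose curvature is $K\ge0$. The hypersurface $M'=M\setminus f^{-1}(-v)$ is connected and complete. By dominated convergence, at each point of $M'$ we have $P_k(0)=\gamma_k|A^\circ|^n$ for one of the two normals. So on the nonempty set $U$ of non-umbilic points, the principal curvatures are $\lambda>0$ and $\mu=-l\lambda/k$, with multiplicities $k$ and $l$.

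*Suppose $k,l\ge2$.* By the Codazzi equations, each principal curvature is constant along its own eigendistribution. They are proportional, so both are locally constant. Hence $U=M'$. Cartan's identity $K+\lambda\mu=0$ gives $K>0$, so $|v|<1$ and $\varphi_v\circ f$ covers a copy of $T_k$. The value of the energy forces the covering to have degree one.

*Suppose $n=3$.* Choose the normal so that $\lambda=-\mu/2$ is simple. Let $e$ be a local unit $\lambda$-eigenfield, let primes denote derivatives along $e$, and put $r=|\mu|^{-2/3}$. The Codazzi equations give
$$\nabla r=r'e,\qquad\nabla_ee=0,\qquad \nabla_Ye=(r'/r)Y\quad(Y\perp e).$$
The Gauss equation then reads $-r''/r=K-\frac12r^{-3}$. So $|\nabla r|^2+Kr^2+1/r$ is locally constant on $U$, and $|\nabla r|$ is bounded on each component. Thus $\mu$ cannot tend to zero at finite distance, and $U=M'$.

If $K=0$, then $M'$ is a Euclidean hypersurface with no convex point, so it is noncompact. Near a point of $f^{-1}(-v)$, the transformation rule gives $|A^\circ|=O(R^{-2})$, where $R$ is the distance to a base point. Then $r\gtrsim R^{4/3}$, which contradicts the gradient bound.

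Hence $K>0$. The Gauss map of $\varphi_v\circ f$ is an immersion into $S^4$ with principal curvatures proportional to $1/\lambda,1/\mu,1/\mu$, so it is minimal. Its volume is $\int|\det A|=V_1<2\omega_3$, so it is embedded by the monotonicity formula. By Otsuki's theorem [Ot], a closed embedded minimal hypersurface of a sphere with two distinct principal curvatures everywhere is a Clifford product. Therefore $\varphi_v\circ f$ embeds $M$ onto the polar of that product, which is $T_1$.

This proves Theorem B, and Theorem A for $n=3$. ∎

## 5. A Gaussian inequality

Apart from $q,w,J_\beta$ and $F$, the notation of this section is local. Put
$$q=\sqrt{\pi/2}=1.25331\ldots,\qquad\epsilon=q-1,\qquad w_0=4-3q=0.24005\ldots,\qquad g(r)=e^{-r^2/2}.$$
Let $H_j$ be the monic Hermite polynomials, so that $H_4=r^4-6r^2+3$. Define
$$w(r)=\begin{cases}1-\epsilon H_4(r),&r\ge0,\\ (w_0-2\epsilon r^2-\epsilon r^4)_+,&r\le0.\end{cases}$$
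For $\rho\in\mathbb R$ and $\beta\ge0$ let
$$J_\beta(s)=(1+\beta s)_+\,e^{-\beta s-s^2/2},\qquad F(\rho,\beta)=\int_{\mathbb R} w(r)J_\beta(r-\rho)\,dr .$$
Note that $\max J_\beta=J_\beta(0)=1$.

**Lemma 5.** *$F\le q\sqrt e$, with equality only at $(1,1)$. The Hessian of $F$ there is negative definite.*

*Proof.* **Step 1: a quadrature formula.** Let
$$\mathcal L\phi=q\,\phi(1)-\int_0^\infty w\phi g\,dr .$$
Gaussian moments give
$$\mathcal L1=\mathcal Lr=\mathcal Lr^2=0,\qquad\mathcal Lr^3=7q-8,\qquad\mathcal Lr^4=24q\epsilon-2q .$$
In particular $F(1,1)=q\sqrt e$.

On $(0,\infty)$, the function $w$ changes sign once, from $+$ to $-$, at some $r_0>1$. Suppose $\phi'''\ge0$. Subtract the quadratic that interpolates $\phi$ doubly at $1$ and simply at $r_0$. The remainder has the sign of $r-r_0$, so $\mathcal L\phi\ge0$.

By Taylor's formula, $\mathcal L\phi=\int_0^\infty K\phi'''$ for a kernel $K$, which is therefore nonnegative. It has mass $(7q-8)/6>0.1288$ and mean $\mathcal Lr^4/(4\mathcal Lr^3)>1.65$.

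**Step 2: the Hessian.** Put $a=\rho-1/\beta\in[-\infty,\infty)$ and $m=\rho-\beta$. For $a<1$ set
$$\theta=\frac1{1-a},\quad\eta=1-\theta,\quad\phi(r)=(\eta+\theta r)e^{m(r-1)},\quad 1+G=\frac{\max(\phi g)}{g(1)}.$$
Then
$$F=\frac{\sqrt e}{1+G}\int_{\mathbb R} w\,\phi_+\,g\,dr.\tag{4}$$
Near $(\rho,\beta)=(1,1)$, the pair $(a,m)$ is a coordinate system centred at that point. To second order,
$$G=\tfrac14(a+m)^2,\qquad \int w\phi_+g=q-\tfrac{7q-8}2m^2+\tfrac{w_0}2a^2 .$$
The form $\frac q4(a+m)^2+\frac{7q-8}2m^2$ is positive definite and at least $0.172a^2$, while $w_0/2<0.121$. So the Hessian is negative definite.

**Step 3: reduction to two cases.** The function $w_+$ has compact support, $J_\beta\le g$, and $\int J_\beta\le e/\beta$. Hence $\limsup F\le0$ as $|\rho|+\beta\to\infty$, and $F$ attains its maximum. At a maximum point,
$$\int w'(r)J_\beta(r-\rho)\,dr=0.\tag{5}$$

Here $w'\ge0$ for $r<0$, and $w'=4\epsilon r(3-r^2)$ for $r>0$. Also $\int_0^\infty r^2(3-r^2)g=0$. On $r>0$, the ratio $J_\beta(r-\rho)/(rg(r))$ is proportional to $(1-a/r)_+e^{mr}$, or to $e^{mr}/r$ if $\beta=0$. It increases if $a,m\ge0$ and decreases if $a,m\le0$.

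So (5) forces one of three possibilities: $a=m=0$, or $a>0>m$, or $a<0<m$. We show that $F<q\sqrt e$ in the last two.

**Step 4: the case $a>0>m$.** Put $\mu=-m$, $x=1/\beta\in(0,1)$ and $B=a+\mu=1/x-x$. With $\chi(\xi)=e^{-B\xi-\xi^2/2}$ and integrals over $(0,\infty)$, set
$$R=\int\chi,\qquad\psi=\int\xi\chi=1-BR,\qquad N=\int w(\xi+a)\,\xi\chi .$$
We must show that
$$N<q\,x\,e^{(x^2-1)/2}.\tag{6}$$

Computing $\int(\xi-x)^2\chi$ and substituting $\xi=x\zeta$ gives
$$R=x+\frac{x^5I}{1+x^2},\qquad I=\int_0^\infty(\zeta-1)^2e^{-\zeta-x^2(\zeta^2/2-\zeta)}\,d\zeta .$$
As a function of $x^2$, the integral $I$ is convex. It equals $1$ at $0$. At $1$ it equals $2\epsilon$ and has derivative $5-4q<0$. Hence $2\epsilon\le I\le1$, and
$$\psi=\kappa x^2,\qquad\kappa=1-\frac{x^2(1-x^2)}{1+x^2}I\in[0.82,1].\tag{7}$$
If $x\le0.3$, then $N\le(1+6\epsilon)x^2<qxe^{-1/2}$, which gives (6). So assume $x\ge0.3$.

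Write $\xi+a=(\xi+B)-\mu$ and use $H_j(\xi+B)\chi=(-1)^j\chi^{(j)}$. Equation (5) becomes
$$B-3\mu+3\mu^2R-\mu^3\psi=0.\tag{8}$$
In the same way $N=\psi+\epsilon(1-h)$, where
$$h=\mu^4\psi-4\mu^3R+6\mu^2-4\mu B+B^2=(a^3+\psi\mu^3)/B .$$
The last equality uses (8).

Put $\sigma=a/(x\mu)$ and $Q=1+x^2+x^4+3x^3\sigma$. Then (8) reads $1+x^3\sigma^3=\kappa Q$. If $\sigma\le\sqrt3$, this gives $(1-\kappa)Q\ge x^2(1+x^2)$. By (7) we would then have
$$(1+x^2)^2\le(1-x^2)Q\le1+3\sqrt3\,x^3(1-x^2)\le1+2x^2,$$
which is false. So $\sigma>1.7$.

With $d=1-x$, it follows that
$$\frac h{d^2}=\frac{(1+x)^2(x\sigma^3+\kappa)}{(1+x\sigma)^3}\ge\frac{(1+x)^2(4.913x+0.82)}{(1+1.7x)^3}>1.11 .$$
The first inequality holds because the expression increases in $\sigma\ge1$. The second is equivalent to $-0.29+0.892x+1.0223x^2-0.54043x^3>0$, which holds on $[0.3,1]$.

Using $I\ge2\epsilon$ in (7), we obtain
$$N\le qx^2+\epsilon d^2\,\frac{(1+x)^2(1+2x^2)}{1+x^2}-\epsilon h<qx^2+\epsilon d^2(2x+3x^2-0.11).$$
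Taylor's theorem at $x=1$ gives $e^{(x^2-1)/2}\ge1-d+d^2-\frac23d^3$. So the right side of (6) is at least $qx^2+\frac q3d^2(x+2x^2)$. Finally $q/(3\epsilon)>1.649$, and $0.351x-0.298x^2<0.11$ for all $x$. This proves (6).

**Step 5: the case $-\infty\le a<0<m$.** Here $0<\eta\le1$. We first show that $m\ge\eta/2$.

Let $M_j=\int_0^\infty r^je^{mr}g$. Then $M_{j+1}=jM_{j-1}+mM_j$ for $j\ge1$. Since $M_0/M_1$ decreases in $m$,
$$U:=M_2/M_1=m+M_0/M_1\le m+q .$$
In (5), the integral over $r>0$ is nonpositive. This says that $\eta(1-mU)\le\theta m(2+mU)$. If $\eta>2m$, then $m<1/2$ and $mU<1$, and we get
$$4<U(3-2m)\le(m+q)(3-2m)<4 .$$
Hence $m\ge\eta/2$.

By (4), it remains to show that
$$\Lambda:=\int_{-\infty}^0w\phi_+g<\mathcal L\phi+qG.\tag{9}$$

*The left side.* For $r\le0$ we have $w(r)\le w_0(1-2r^2)_+$. So
$$e^m\Lambda\le w_0\int_0^\infty(1-2r^2)_+(\eta-\theta r)_+\,dr .$$
The integral equals $\eta^2(1+|a|)(3-a^2)/6$ if $|a|\le1/\sqrt2$, and $\sqrt2\eta/3-\theta/8$ otherwise. It is at most $\min(0.712\eta^2,\,0.472\eta)$. Therefore
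$$e^m\Lambda\le\min(0.171\eta^2,\ 0.114\eta).\tag{10}$$

*The right side.* The function $\phi'''=m^2\big(3\theta+m(\eta+\theta r)\big)e^{m(r-1)}$ is convex and increasing on $r\ge0$. Step 1 and Jensen's inequality give
$$\mathcal L\phi\ge0.3864\,m^2(\theta+m/3)\,e^{0.65m}.$$
Next evaluate $\phi g$ at $1-s$, where $s=(\eta-m)_+/(1+\theta)$. Since $1-\theta s\ge\theta$, we have $\log(1-\theta s)+\theta s\ge-\theta s^2/2$. Thus
$$G\ge\log(1+G)\ge\frac{(\eta-m)_+^2}{2(1+\theta)} .$$
Using $m\ge\eta/2$ and Cauchy–Schwarz,
$$e^m(\mathcal L\phi+qG)\ge\frac{\eta^2}{Z(\eta)},\qquad Z(\eta)=\frac{2.59\,e^{-0.825\eta}}{1-5\eta/6}+1.6\,(2-\eta)e^{-\eta/2}.$$

The function $Z$ is convex on $[0,1]$, with $Z(0)=5.79$, $Z(0.8)<5.4$ and $Z(1)<7.8$. So $Z<1/0.171$ on $[0,0.8]$, and $Z<8\eta$ on $[0.8,1]$. Together with (10), this proves (9). ∎

## 6. Theorem A in high dimensions

From now on $k=1$, $l=n-1$, and $n$ is large. The letter $C$ denotes absolute constants.

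### 6.1. The weight

Define the nondecreasing $C^1$ function
$$y_n(r)=\begin{cases}-r^2,&r\le0,\\(n+2)\sin^2(r/\sqrt n),&0\le r\le\pi\sqrt n/2,\\ n+2,&r\ge\pi\sqrt n/2.\end{cases}$$
Set
$$D_n=\frac n{2(n+2)}(y_n')^2-(y_n-2)^2,\qquad q_n=\frac n{\sqrt l}\int_0^{\pi/2}\cos^n\sigma\,d\sigma .$$
Then $q_n\to q$. Let $w_n=q_n+(q_n-1)D_n$ for $r\ge0$, and let $w_n$ be the positive part of this expression for $r\le0$.

For $r\ge0$ we have $D_n=-4+6y_n-\frac{n+4}{n+2}y_n^2$. It follows that, for large $n$:

* $w_n$ is continuous, and $w_n\to w$ locally uniformly;
* $|w_n|\le C(1+r^4)$ and $w_n\le C\,\mathbf 1_{[-1,3]}$;
* the negative part $(w_n)_-=\max(-w_n,0)$ is nondecreasing.

Beta integrals show that $D_n(\sqrt n\sigma)$ has mean $-1,0,-1$ with respect to $\tan^j\sigma\cos^n\sigma\,d\sigma$ on $[0,\pi/2]$, for $j=0,1,2$ respectively. Hence, for every polynomial $\Pi$ of degree at most two,
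$$\int_0^{\pi/2}w_n(\sqrt n\sigma)\,\Pi(\tan\sigma)\cos^n\sigma\,d\sigma=\frac{q_n\sqrt l}{n}\,\Pi(l^{-1/2}).\tag{11}$$

**Lemma 6.** *Let $C_n=q_n\omega_{n+1}/V_1$. Then $\sqrt n\,C_n\to q\sqrt e$. For large $n$, all $\tau\in\mathbb R$ and all $t_1<t_2<t_1+\pi$, the function $J(t)=\sin(t-t_1)\sin^l(t_2-t)$ on $[t_1,t_2]$ satisfies*
$$\int_{t_1}^{t_2}w_n\big(\sqrt n(t-\tau)\big)J(t)\,dt\le C_n\max J .$$
*Equality holds only for $(t_1,t_2)=(\tau,\tau+\pi/2)$.*

*Proof.* Let $t^*$ be the maximum point of $J$. Put $b=\cot(t^*-t_1)>0$, $\beta=b/\sqrt n$ and $\rho=\sqrt n(t^*-\tau)$. For $\sigma=s/\sqrt n$, the function $J(t^*+\sigma)/J(t^*)$, extended by zero, is
$$J_{n,\beta}(s)=\cos^n\sigma\,(1+b\tan\sigma)_+\big(1-\tfrac bl\tan\sigma\big)_+^l\,\mathbf 1_{|\sigma|<\pi/2}.$$
We must maximize $F_n(\rho,\beta)=\int w_n(r)J_{n,\beta}(r-\rho)\,dr$.

Consider first the model $(t_1,t_2)=(\tau,\tau+\pi/2)$, where $J(\tau+\sigma)=\tan\sigma\cos^n\sigma$. Its parameters $(\rho_n,\beta_n)$ tend to $(1,1)$. We have $V_1=2\pi\omega_l\max J$ and $\omega_{n+1}=2\pi\omega_l/n$. So (11) gives $F_n(\rho_n,\beta_n)=\sqrt n\,C_n$.

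Every first variation of $J/\max J$ at the model has the form $\Pi(\tan\sigma)\cos^n\sigma$ with $\deg\Pi\le2$. It vanishes at the peak, where $\tan\sigma=l^{-1/2}$. By (11), $(\rho_n,\beta_n)$ is a critical point of $F_n$.

We have $0\le J_{n,\beta}\le J_\beta$, because $\cos^n\sigma\le e^{-s^2/2}$ and $(1+z)_+e^{-z}$ decreases away from $z=0$. Dominated convergence gives $F_n\to F$ locally uniformly on $\mathbb R\times[0,\infty)$. As in Step 3 of Lemma 5, $\limsup F_n\le0$ as $|\rho|+\beta\to\infty$, uniformly in $n$.

Near $(1,1)$ the convergence is in $C^2$. Indeed, on the support of $J_{n,\beta}$, its derivatives in $(s,\beta)$ of order at most two converge to those of $J_\beta$ and are bounded by $Ce^{-s^2/4}$. The only boundary term arises in the second derivatives, at the simple left zero. It involves only the value of $w_n$ and first derivatives of $J_{n,\beta}$ there, so it also converges.

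By Lemma 5, for large $n$ the function $F_n$ is strictly concave on a fixed disc about $(1,1)$, and it is smaller than $F_n(\rho_n,\beta_n)$ outside that disc. So $(\rho_n,\beta_n)$ is its unique maximum point. ∎

### 6.2. Weights that change sign

Lemma 3(a) requires a nonnegative weight, but $w_n$ changes sign. The next lemma pays for the negative part with critical points of index two.

**Lemma 7.** *Use setting (I), and suppose $H_1(M;\mathbb Z_2)=\mathbb Z_2$ with generator $\alpha$. Let $W$ be continuous on $[0,\pi]$, with $W_-$ nondecreasing. Then $\int_SW(c)\le\int_{\mathcal N}\Psi$, where*
$$\Psi=\Big(\int_0^\pi W(t)\sin^nt\,P_1(\cot t)\,dt\Big)_++\int_0^\pi W_-(t)\sin^nt\,P_2(\cot t)\,dt .$$

*Proof.* Both sides are continuous in $f$ for the $C^2$ topology. So we may assume that $f$ is self-transverse.

Then, for almost every $p$, the function $d_p=d(p,f(\cdot))$ is Morse with distinct critical values. Indeed, if two local branches of critical values agreed on a set of positive measure, their gradients would agree somewhere on that set. The two critical points would then have the same image and the same tangent plane.

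At a critical point of index one, the descending arc has two halves, tangent to the two $\kappa_1$-directions. Call $(z,t)$ *closing* if it has index one and these halves lie in the same component of $\{d_p<t\}$, where $p=\Phi(z,t)$. This is an open condition.

For fixed $z$, the balls of radius $t$ about $\Phi(z,t)$ increase with $t$. So the closing times form a terminal subinterval of $\{t:\kappa_2<\cot t<\kappa_1\}$. Since $W$ is first nonnegative and then nonpositive, the integral of $W\sin^nt\,P_1(\cot t)$ over this subinterval is at most the first term of $\Psi$.

Now fix a generic $p$. The closing points are exactly those at which the first Betti number of $\{d_p\le t\}$ rises. One of them has value $c(p)$. At each of the others, the dimension of
$$\ker\big(H_1(\{d_p\le t\};\mathbb Z_2)\to H_1(M;\mathbb Z_2)\big)$$
rises by one. This dimension ends at zero. It drops only at points of index two, and by at most one each time.

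So the other closing points can be matched injectively with later points of index two. Since $W_-$ is nondecreasing,
$$W(c(p))\le\sum_{\text{closing}}W(t)+\sum_{\text{index }2}W_-(t).$$
Integrate over $p$ and apply the area formula to $\Phi$. ∎

**Lemma 8.** *Fix $C_0$. Let $W(t)=w_n(\sqrt n(t-\tau))$ with $\sqrt n\,|\tau-\pi/2|\le C_0$. For $n$ sufficiently large in terms of $C_0$,*
$$\Psi(x,\nu)+\Psi(x,-\nu)\le C_n\gamma_1|A^\circ|^n .$$
*At a non-umbilic point, equality forces $\kappa_1=l^{-1/2}$ and $\kappa_2=\dots=\kappa_n=-l^{1/2}$ for one of the two normals.*

*Proof.* In this proof $C$ may depend on $C_0$. Both sides vanish at umbilic points, so assume $A^\circ\ne0$. The bounds $|w_n|\le C(1+r^4)$ and $\sin^nt\le e^{-n(t-\pi/2)^2/2}$ give
$$\int_0^\pi|W|\sin^nt\,dt\le C\,C_n.\tag{12}$$

Choose $\nu$ so that $\kappa_1$ is at least as far from the mean curvature as $\kappa_n$ is. Let $\mu$ be the mean of $\kappa_2,\dots,\kappa_n$, and put
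$$d=\kappa_1-\mu,\qquad z_i=\frac{\kappa_i-\mu}d,\qquad\delta^2=\sum_{i\ge2}z_i^2,\qquad\bar e=\frac{l^l}{n^n}d^n\ge\frac{d^n}{en}.$$
Lemma 1 gives $e_1,e_{n-1}\le\bar e$. Moreover
$$\gamma_1|A^\circ|^n=\bar e\,(1+n\delta^2/l)^{n/2}.\tag{13}$$

*Suppose $\delta\ge1/10$.* By (12), the left side of the lemma is at most $CC_n(e_1+e_{n-1}+e_2+e_{n-2})$. By (13) and Lemma 1, this is at most
$$C\big(1.01^{-n/2}+\gamma_2/\gamma_1\big)\,C_n\gamma_1|A^\circ|^n .$$
By (1), the required inequality holds strictly for large $n$.

*Suppose $\delta<1/10$.* Write $z=(\kappa-\mu)/d$ and
$$\bar P(\kappa)=d^n(1-z)z^l\,\mathbf 1_{[0,1]}(z).$$
The maximum of $\bar P$ is $\bar e$.

For $|z|\le2\delta$, both $\bar P$ and $|\det(\kappa-A)|$ are at most $2d^n(3\delta)^l\le C\delta^2\bar e$. This range contains the supports of all $P_j$ with $j\ge2$.

For $2\delta<z\le1$, use $\sum_{i\ge2}z_i=0$ and the inequality $\log(1-y)\ge-y-y^2$ for $|y|\le\frac12$. They give
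$$1-\delta^2/z^2\le\prod_{i\ge2}(1-z_i/z)\le1 .$$
So in this range $|P_1-\bar P|\le\delta^2d^n(1-z)z^{l-2}\le C\delta^2\bar e$.

The function $\bar J(t)=\sin^nt\,\bar P(\cot t)$ is a positive multiple of a function as in Lemma 6, and $\max\bar J\le\bar e$. By Lemma 6 and (12),
$$\Psi(x,\nu)+\Psi(x,-\nu)\le C_n\big(\max\bar J+C\delta^2\bar e\big)\le C_n\bar e\,(1+C\delta^2).$$
By (13), $\gamma_1|A^\circ|^n\ge\bar e(1+n\delta^2/2)$. This proves the inequality for $n>2C$.

Equality requires $\delta=0$. It requires equality in Lemma 6, which means $\kappa_1\mu=-1$. It also requires $\max\bar J=\bar e$, which means $\mu=-l\kappa_1$. These conditions give the stated curvatures. ∎

### 6.3. End of the proof

Suppose $M$ is not homeomorphic to $S^n$ and $\mathcal E(f)\le\mathcal E_1$. By Lemma 2, $H_1(M;\mathbb Z_2)=\mathbb Z_2$. Use setting (I).

**Balancing.** For each $|v|\le1$ there is a unique $\tau(v)$ such that
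$$u_v=y_n\big(\sqrt n\,(c_v-\tau(v))\big)-2$$
has mean zero. Uniqueness holds because $y_n$ is strictly increasing wherever it is less than $n+2$. By Lemma 3(b), $\tau(v)$ and $u_v$ depend continuously on $v$.

For $|v|=1$, the vector $\int_Su_v\,p$ is a negative multiple of $v$. By Brouwer's theorem it vanishes for some $|v|<1$. Replace $f$ by $\varphi_v\circ f$, and write $c,\tau,u$ for the resulting objects.

**Location of $\tau$.** By Lemma 1,
$$\mathcal A(0,t)\le2V_1\sin^nt\le\pi\omega_n\sin^nt .$$
By Lemma 3(a), the variable $s=\sqrt n(c-\pi/2)$ has density at most $Ce^{-s^2/2}$ under the uniform probability measure on $S$. The mean of $y_n\big(s-\sqrt n(\tau-\pi/2)\big)$ is $2$, and for large $n$
$$3\cdot\mathbf 1_{r\ge2}-r_-^2\le y_n(r)\le2r_+^2 .$$
Hence $\sqrt n\,|\tau-\pi/2|\le C_0$ for an absolute constant $C_0$.

**The spectral gap.** The function $u$ is orthogonal to the constants and to the linear functions. The next eigenvalue of the Laplacian on $S^{n+1}$ is $2(n+2)$, so
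$$\int_S|\nabla u|^2\ge2(n+2)\int_Su^2 .$$
Since $|\nabla c|=1$, this says that $\int_SD_n(\sqrt n(c-\tau))\ge0$.

Put $W(t)=w_n(\sqrt n(t-\tau))$. Since $q_n>1$, Lemmas 7 and 8 give
$$q_n\omega_{n+1}\le\int_SW(c)\le\int_{\mathcal N}\Psi\le C_n\gamma_1\mathcal E(f)=q_n\omega_{n+1}\,\frac{\mathcal E(f)}{\mathcal E_1}.$$
Thus $\mathcal E(f)=\mathcal E_1$, and equality holds in Lemma 8 at every point.

It follows that $|A^\circ|$ equals a fixed positive constant on the nonempty set of non-umbilic points. That set is therefore all of $M$. So $f$ has the constant principal curvatures of $T_1$ and covers a copy of $T_1$. The covering has degree one because $\mathcal E(f)=\mathcal E_1$. This completes the proof of Theorem A. ∎

## References

* [Gh] N. Ghoussoub, *Duality and Perturbation Methods in Critical Point Theory*, Cambridge Univ. Press, 1993.
* [GLW] Z. Guo, H. Li, C. Wang, The second variational formula for Willmore submanifolds in $S^n$, *Results Math.* 40 (2001).
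* [Gu] M. Guaraco, Min–max for phase transitions and the existence of embedded minimal hypersurfaces, *J. Differential Geom.* 108 (2018).
* [H] J. Hersch, Quatre propriétés isopérimétriques de membranes sphériques homogènes, *C. R. Acad. Sci. Paris* 270 (1970).
* [HT] J. Hutchinson, Y. Tonegawa, Convergence of phase interfaces in the van der Waals–Cahn–Hilliard theory, *Calc. Var. PDE* 10 (2000).
* [MN] F. C. Marques, A. Neves, Min-max theory and the Willmore conjecture, *Ann. of Math.* 179 (2014).
* [Mo] L. Modica, The gradient theory of phase transitions and the minimal interface criterion, *Arch. Rational Mech. Anal.* 98 (1987).
* [NW] R. Ni, P. Wang, The Willmore conjecture for 2-tori in the $n$-sphere, arXiv:2612.14351.
* [NWX] R. Ni, P. Wang, Z. Xie, On the Willmore energy of flat $n$-tori in $\mathbb R^N$ and Chen's conjecture for $n$-tori, arXiv:2609.36491.
* [O] OpenAI, The Solomon–Yau least-volume theorem, preprint, 23 September 2026, github.com/openai/math.
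* [Ot] T. Otsuki, Minimal hypersurfaces in a Riemannian manifold of constant curvature, *Amer. J. Math.* 92 (1970); On integral inequalities related with a certain nonlinear differential equation, *Proc. Japan Acad.* 48 (1972).
* [P] U. Pinkall, Inequalities of Willmore type for submanifolds, *Math. Z.* 193 (1986).
* [TW] Y. Tonegawa, N. Wickramasekera, Stable phase interfaces in the van der Waals–Cahn–Hilliard theory, *J. Reine Angew. Math.* 668 (2012).
* [V] C. Viterbo, Symplectic topology as the geometry of generating functions, *Math. Ann.* 292 (1992).
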